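\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\Z}{\mathbb Z}
\newcommand{\X}{\mathcal X}
\newcommand{\g}{\mathfrak g}
\newcommand{\s}{\mathfrak s}
\newcommand{\m}{\mathfrak m}

\newtheorem{dummy}{Dummy}
\numberwithin{dummy}{section}
\numberwithin{equation}{section}
\newtheorem{lemma}[dummy]{Lemma}
\newtheorem{theorem}[dummy]{Theorem}
\newtheorem{prop}[dummy]{Proposition}
\newtheorem{cor}[dummy]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[dummy]{Definition}

\begin{document}

\title[Ideally constrained Lie algebras]{Ideally constrained Lie algebras\\ over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A graded Lie algebra is ideally constrained if each of its nonzero graded ideals lies between two Lie powers a bounded distance apart. The class contains the algebras of maximal class and the thin algebras, and hence the Nottingham algebras.

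We prove that an infinite-dimensional ideally constrained Lie algebra over a finite field, of any characteristic, is either periodic or built on an algebra of maximal class by tensoring with a truncated polynomial ring. Those that arise from pro-$p$ groups are always periodic.
\end{abstract}

\maketitle

\section{Introduction}

This paper determines, up to a finite-dimensional part, all the {\em ideally constrained} Lie algebras over a finite field that are not periodic. Every one of them turns out to be built on a graded Lie algebra of maximal class.

The condition originates in group theory. A pro-$p$ group has finite {\em obliquity}~\cite{KLP} when its normal subgroups stay within a bounded distance of its lower central series, and the standard examples of such groups have a periodic structure~\cite{BGJMS}. Gavioli and Monti~\cite{GM} introduced the analogue for a graded Lie algebra $L$ generated by $L_1$. They call $L$ {\em ideally $r$-constrained} if every nonzero graded ideal lies between $L^i$ and $L^{i+r}$ for some $i$. With $r=1$ and two generators one finds the algebras of {\em maximal class} and the {\em thin} algebras of~\cite{CMNS}. The components of a thin algebra have dimension one or two, and those of dimension two are its {\em diamonds}.

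In positive characteristic periodicity already fails for algebras of maximal class. After Shalev had found insoluble periodic examples~\cite{Sha}, Caranti, Mattarei and Newman produced uncountably many aperiodic ones by repeated {\em inflation}~\cite{CMN}. The algebras of maximal class were then classified by Caranti and Newman~\cite{CN} and, in characteristic two, by Jurman~\cite{Jur}.

Thin algebras have been studied one family at a time, according to the degree of the second diamond, and the same picture has kept emerging. Some members of a family are loop algebras. Uncountably many more come from algebras of maximal class, through a construction special to that family. This happens when the second diamond has degree $2q-1$~\cite{CM} or $q$~\cite{You}, where $q$ is a power of the characteristic, and when all components but the second are diamonds~\cite{ACG}. The last of those papers also obtains $r$-constrained algebras with $r>1$ in this way. The most complete result is the classification by Avitabile, Caranti and Mattarei~\cite{ACM} of the {\em Nottingham algebras}, the thin algebras of characteristic $p>3$ with second diamond in degree $q>5$. It rests on the types of the diamonds and on detailed calculations with them, and those tools have no counterpart for larger $r$ or for more generators.

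Theorem~\ref{thm:main} shows that over a finite field this picture holds for every ideally constrained algebra. Either $L$ is periodic, or it has an ideal of finite codimension of the form $M^3\otimes O$, where $M$ is an algebra of maximal class over a finite extension field and $O$ is a truncated polynomial ring. There is no restriction on the characteristic, on $r$, or on the number of generators, and the proof uses no previous classification. The theorem also explains why the constructions of~\cite{CM,You} need $M$ to have just two two-step centralizers (Corollary~\ref{cor:thin}). It implies that an ideally constrained algebra associated with a pro-$p$ group is periodic (Corollary~\ref{cor:groups}).

The result has three limitations. The field must be finite, whereas~\cite{ACM} allows any field. We do not list the periodic algebras, which is a problem about cyclic gradings of finite-dimensional Lie algebras, and so we do not recover the explicit list of~\cite{ACM}. Finally, a pro-$p$ group of finite obliquity need not have an ideally constrained Lie algebra, and then our methods do not apply to it.

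Our approach is to study $L$ through limits of its shifted adjoint module, which we introduce in Section~\ref{sec:modules}, and through invariant trilinear forms on them. Such a form may vanish on a half-plane of degrees, and in Section~\ref{sec:support} we call it a {\em cut}. Sections~\ref{sec:periodic} and~\ref{sec:built} describe the two kinds of algebras that occur, and Section~\ref{sec:aperiodic} states the main result. In Section~\ref{sec:criterion} we prove that an algebra with no cut is periodic, and in Section~\ref{sec:recover} we recover an algebra of maximal class from a cut. Three auxiliary calculations are postponed to Section~\ref{sec:general}.

\section{Constrained algebras and their modules}\label{sec:modules}

Throughout the paper $F$ is a finite field of characteristic $p$, and $L=\bigoplus_{i\ge1}L_i$ is an infinite-dimensional graded Lie algebra over $F$, generated by the finite-dimensional component $L_1$. Thus $L^n=\bigoplus_{i\ge n}L_i$. The enveloping algebra $U=\bigoplus_{k\ge0}U_k$ of $L$ is graded, and $U_k$ is spanned by the products of $k$ elements of $L_1$.

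Modules are $\Z$-graded right modules, and operators act on the right. Submodules and ideals are graded. Homomorphisms are homogeneous, of any degree. The {\em tails} of a module $W$ are the submodules $W_{\ge a}=\bigoplus_{i\ge a}W_i$, and its {\em shifts} are given by $W[k]_i=W_{i+k}$. We write $\Hom(W,W')$ for the span of the homogeneous $F$-linear maps, on which $L$ acts by $\phi\cdot x=\phi x-x\phi$. In particular we have the modules $\End(W)$ and $W^*=\Hom(W,F)$.

\begin{definition}
The algebra $L$ is {\em $r$-constrained} if $uU_r=L_{i+r}$ for every $i$ and every nonzero $u\in L_i$. It is {\em constrained} if it is $r$-constrained for some $r\ge1$.
\end{definition}

This is a restatement of the condition of~\cite{GM}. From now on $L$ is $r$-constrained, with $r$ fixed. Every nonzero ideal of $L$ contains some $L^n$, and so $L$ is soluble precisely when some $L^n$ is abelian.

\begin{definition}
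A module $W$ is {\em constrained} if $W_i\ne0$ for all $i\in\Z$, and $wU_r=W_{i+r}$ for every $i$ and every nonzero $w\in W_i$.
\end{definition}

\begin{lemma}\label{lemma:basic}
Let $W$ and $W'$ be constrained modules.
\begin{itemize}
\item[(a)] We have $W_iL_1=W_{i+1}$ and $\dim W_i\le\dim U_r$. If $0\ne w\in W_i$ then $wU_k\ne0$ for all $k$, and $wU_k=W_{i+k}$ for $k\ge r$.
\item[(b)] The shifts and the dual of $W$ are constrained.
\item[(c)] A nonzero homomorphism from a tail of $W$ to $W'$ is injective, and its image contains a tail. A nonzero homomorphism $W\to W'$ is bijective.
\end{itemize}
The first assertion of (c) also holds with $L$ in place of $W$ and $W'$.
\end{lemma}

\begin{proof}
Assertion~(a) follows from $W_{i+1}=W_{i+1-r}U_{r-1}L_1$ and the definition. A module with nonzero components of finite dimension is constrained when $wU_r$ is not annihilated by $\phi$, for all nonzero $w\in W_i$ and $\phi\in(W_{i+r})^*$. This condition is self-dual, which gives~(b).

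A nonzero kernel contains a tail. The image is then bounded above in degree, and so it is zero by~(a). Finally, a submodule of $W'$ which is nonzero in every degree equals $W'$.
\end{proof}

We will often pass to limits. Once bases of $L_1$ and of the components $W_i$ are chosen, a constrained module is a two-sided sequence of tuples of matrices. These come from a finite set, because $F$ is finite. A sequence of modules {\em converges} to $W$ if in each fixed degree their matrices eventually agree with those of $W$. By a diagonal argument every sequence has a convergent subsequence. The limit is a constrained module, because each condition to be checked involves finitely many degrees. The same applies to the shifts $L[k]$ as $k\to\infty$, and to modules equipped with countably many homogeneous linear or multilinear maps of fixed degrees. We pass to subsequences without comment.

Let $\X$ be the class of faithful constrained modules. The following fact is proved in Section~\ref{sec:general}.

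\begin{prop}\label{prop:X}
Suppose $L$ is insoluble. Then $\X$ is closed under shifts, duals and limits, and it contains every limit of the shifts $L[k]$ as $k\to\infty$. Every tail of a module in $\X$ is faithful.
\end{prop}

\section{The support of an invariant form}\label{sec:support}

A {\em form} on a triple $(A,B,C)$ of modules is a trilinear map $t\colon A\times B\times C\to F$ which vanishes on $A_i\times B_j\times C_k$ unless $i+j+k=0$, and satisfies
\[
t(ax,b,c)+t(a,bx,c)+t(a,b,cx)=0\qquad\text{for }x\in L.
\]
An {\em intertwiner} is a homomorphism $\beta\colon A\otimes B\to C$ of degree zero. It amounts to a form on $(A,B,C^*)$. The action of $L$ on a module $W$ is an intertwiner $W\otimes L\to W$.

The {\em support} of $t$ is the set of points $(i,j,k)$ such that $t$ is nonzero on $A_i\times B_j\times C_k$. We say that $t$ {\em vanishes} at the other points. Suppose the three modules are constrained, or else that $B=L$ and $j\ge1$. Since each component is obtained from the previous one by applying $L_1$, invariance gives the following rule.

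\smallskip
{\em Let $i+j+k=-1$. If $t$ vanishes at two of the points $(i+1,j,k)$, $(i,j+1,k)$ and $(i,j,k+1)$, then it vanishes at the third.}
\smallskip

For $a+b+c\le0$ we call
\[
\Delta(a,b,c)=\{(i,j,k): i+j+k=0,\ i\ge a,\ j\ge b,\ k\ge c\}
\]
a {\em triangle} of {\em size} $-(a+b+c)$. The triangle $\Delta(a,b,c-1)$ is obtained from it by adding one side. If $t$ vanishes on $\Delta(a,b,c)$, then by the rule it vanishes either at all points of the new side or at none. We refer to this as the {\em support argument}, borrowing the name of a different vanishing device in~\cite{ACM}.

\begin{definition}
A {\em cut} is a nonzero form on three modules in $\X$ which vanishes whenever one specified argument lies in some fixed tail.
\end{definition}

\begin{lemma}\label{lemma:triangle}
Suppose $L$ is insoluble and admits no cut. Then there is an integer $\ell$ such that none of the following forms vanishes on a triangle $\Delta(a,b,c)$ of size at least $\ell$:
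\begin{itemize}
\item[(a)] the nonzero forms on three modules in $\X$;
\item[(b)] the forms on $(W,L,W^*)$ given by the action of $L$ on a module $W\in\X$, where we require $b\ge1$.
\end{itemize}
\end{lemma}

\begin{proof}
We claim that, for a suitable $\ell$, if one of those forms vanishes on a triangle $\Delta(a,b,c)$ of size at least $\ell$ then it vanishes on $\Delta(a,b,c-1)$. Otherwise there are counterexamples of unbounded size, and in each of them the whole new side lies in the support. Shift the three modules so that a middle point of that side becomes the origin. In case~(b) this shifts $L$ by amounts that tend to infinity. By Proposition~\ref{prop:X} a limit is a form on three modules in $\X$. Its support contains the origin and no point with $k>0$, and so it is a cut.

In case~(a) the claim applies to all three sides, by symmetry, and hence the form is zero. In case~(b) it yields $W_{\ge a}L^b=0$, against Proposition~\ref{prop:X}.
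\end{proof}

\section{Periodic constrained algebras}\label{sec:periodic}

The facts in this section are elementary, and we include them for completeness. Periodic just infinite algebras are studied in~\cite{GMS}.

\begin{definition}
The algebra $L$ is {\em periodic} if for some $n$ there is a nonzero homomorphism of $L$-modules $\tau\colon L^n\to L$ of positive degree.
\end{definition}

Let $\pi$ be the degree of $\tau$. By Lemma~\ref{lemma:basic}, after increasing $n$ we may assume that $\tau$ maps $L^n$ bijectively onto $L^{n+\pi}$. Then $S=L^n/L^n(\tau-1)$ is a finite-dimensional Lie algebra, graded modulo $\pi$, and $L_i$ maps bijectively onto $S_{\bar i}$ for $i\ge n$. Hence
\[
L^n\cong\bigoplus_{i\ge n}S_{\bar i}\otimes T^i
\]
is a tail of a loop algebra, where $T$ is an indeterminate. The maps $L_i\times L_1\to L_{i+1}$ determine $L$ and are eventually periodic in $i$. Consequently there are only countably many periodic constrained algebras over $F$.

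\begin{prop}\label{prop:soluble}
If $L$ is soluble then it is periodic.
\end{prop}

\begin{proof}
Let $L^n$ be abelian, so that it is a module for $\bar L=L/L^n$. If $Q\ge n$ is a power of $p$ then $a^Q$ is central in the enveloping algebra of $\bar L$, for each $a$ in a homogeneous basis of $\bar L$. If all those central elements annihilated $L^n$, then $L^n=L_nU$ would have finite dimension by the Poincar\'e--Birkhoff--Witt theorem. Hence one of them induces the required homomorphism.
\end{proof}

To prove periodicity it is enough to find one periodic module.

\begin{prop}\label{prop:module}
Suppose $L$ is insoluble and $W\in\X$. If there is a nonzero homomorphism $\tau\colon W_{\ge a}\to W$ of positive degree, then $L$ is periodic.
\end{prop}

\begin{proof}
Let $\pi$ be the degree of $\tau$. After increasing $a$ we may assume that $\tau$ maps $W_{\ge a}$ bijectively onto $W_{\ge a+\pi}$. Let $\mathcal E_n$ be the finite set of linear operators on $W_{\ge a}$ which have degree $n$ and commute with $\tau$. Multiplication by $\tau$ is a bijection $\mathcal E_n\to\mathcal E_{n+\pi}$ for $n\ge0$.

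The representation $\rho$ of $L$ on $W_{\ge a}$ is faithful, and maps $L_n$ into $\mathcal E_n$. Two of the subspaces $\rho(L_{1+k\pi})\tau^{-k}$ of $\mathcal E_1$ coincide, and so $\rho(L_{n+h\pi})=\rho(L_n)\tau^h$ for some $n,h>0$. Taking commutators with $\rho(L_1)$ we obtain $\rho(L^{n+h\pi})=\rho(L^n)\tau^h$. Thus multiplication by $\tau^h$ induces the required homomorphism.
\end{proof}

\section{The other family of constrained algebras}\label{sec:built}

Let $E$ be a finite extension of $F$. An algebra of {\em maximal class} over $E$ is a graded Lie algebra $M=\bigoplus_{k\ge1}M_k$, generated by $M_1$, with $\dim_EM_1=2$ and $\dim_EM_k=1$ for all $k>1$. Its {\em two-step centralizers} are the centralizers in $M_1$ of the components $M_k$ with $k>1$. Regarded as an algebra over $F$, such an $M$ is $1$-constrained.

Given a truncated polynomial ring $O=E[\xi_1,\dots,\xi_m]/(\xi_1^p,\dots,\xi_m^p)$, we form the Lie algebra
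\[
\mathcal G(M,O)=(M\otimes_EO)\rtimes\Der_E(O).
\]
Suppose $M$ has a second grading, by {\em weight}, in which two elements forming a basis of $M_1$ are homogeneous of positive weights. Equal weights are always possible. If we also give negative weights to the $\xi_i$, then $\mathcal G(M,O)$ is graded by weight.

\begin{definition}\label{def:built}
The algebra $L$ is {\em built on} $M$ if, for some $O$ and some choice of weights, it is isomorphic to an $F$-subalgebra of $\mathcal G(M,O)$ which contains $M^3\otimes O$ with finite codimension, in such a way that $L_i$ has weight $i$.
\end{definition}

The basic example is the {\em inflation} of~\cite{CMN}. Here $m=1$, and one takes the $E$-subalgebra generated by $\partial/\partial\xi_1+X\otimes\xi_1^{p-1}$ and $Y\otimes\xi_1^{p-1}$, where $X,Y$ is a basis of $M_1$. This is again an algebra of maximal class, and it contains $M^2\otimes O$. Inflating $m$ times gives an algebra of maximal class which has $M^3\otimes O$ as an ideal of finite codimension, where now $O$ has $m$ variables.

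Young's Nottingham algebras $\mathcal T_{q,2}(M)$, see~\cite[Section~7]{ACM}, are an example with unequal weights. There $O$ is a divided power algebra of dimension $q$, and the two generators of $M$ have weights $q-1$ and $q$. Proper extensions $E$ occur for the thin algebras of~\cite{ACG}.

The algebras $M$ themselves are known. We quote their classification, which we use only in Corollary~\ref{cor:commensurable}.

\begin{theorem}[\cite{CN,Jur}]\label{thm:CN}
An algebra of maximal class over a field of characteristic $p>0$ is either the limit of an infinite sequence of inflations, or is obtained by finitely many inflations from an Albert--Frank--Shalev algebra or, when $p=2$, from a bi-Zassenhaus loop algebra (soluble limits included). In the second case its sequence of two-step centralizers is eventually periodic.
\end{theorem}

\section{Aperiodic constrained algebras}\label{sec:aperiodic}

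We can now state our main result.

\begin{theorem}\label{thm:main}
Let $L$ be an infinite-dimensional $r$-constrained Lie algebra over a finite field $F$. Then
\begin{itemize}
\item[(1)] either $L$ is periodic,
\item[(2)] or $L$ is built on an algebra $M$ of maximal class over a finite extension $E$ of $F$, whose two generators have weights differing by at most $r$.
\end{itemize}
\end{theorem}

The theorem is assembled as follows. If $L$ is not periodic then it is insoluble, by Proposition~\ref{prop:soluble}. It admits a cut by Theorem~\ref{thm:criterion}, and then Theorem~\ref{thm:recover} shows that~(2) holds.

In particular, all but countably many constrained algebras over $F$ are built on algebras of maximal class. If we disregard the grading, we may dispense with $O$.

\begin{cor}\label{cor:commensurable}
If $L$ is not periodic, then it has an ideal of finite codimension which is isomorphic, as an ungraded Lie algebra over $F$, to an ideal of finite codimension in an algebra of maximal class over $E$. Moreover, $M$ is the limit of an infinite sequence of inflations.
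\end{cor}

\begin{proof}
The ideal $M^3\otimes O$ of $L$ is also an ideal of finite codimension in an $m$-fold inflation of $M$. Suppose the two-step centralizers of $M$ were eventually periodic, with period $\pi$. For large $n$, an $E$-linear bijection $M_n\to M_{n+\pi}$ would extend to a homomorphism of $M$-modules $\tau\colon M^n\to M$, homogeneous of positive weight. Then $\tau\otimes1$ would commute with $\mathcal G(M,O)$, and $L$ would be periodic. Now Theorem~\ref{thm:CN} applies.
\end{proof}

The next consequence holds in every characteristic, and wherever the second diamond may be.

\begin{cor}\label{cor:thin}
Let $L$ be a thin algebra over a finite field $F$. If the set of degrees of its diamonds is not eventually periodic, then $L$ is built on an algebra of maximal class over $F$ which has exactly two distinct two-step centralizers, and whose generators have consecutive weights.
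\end{cor}

\begin{proof}
We are in case~(2), with $r=1$. For large $i$ the component $L_i$ is the part of weight $i$ in $M^3\otimes O$, and so it is a vector space over $E$. If $E\ne F$ then all those components are diamonds. Hence $E=F$.

If the generators $X$ and $Y$ of $M$ had equal weights, or if $M$ had only one two-step centralizer, then the weights of the $M_k$ with $k>1$ would form an arithmetic progression, and $\dim L_i$ would be eventually periodic. Thus the weights of $X$ and $Y$ differ by one. Since $\dim M_{k+1}=1$, one of $[M_k,X]$ and $[M_k,Y]$ vanishes for each $k>1$.
\end{proof}

Our last consequence applies, in particular, to all thin pro-$p$ groups, for every prime $p$.

\begin{cor}\label{cor:groups}
Let $G$ be an infinite pro-$p$ group with lower central series $(G_i)_{i\ge1}$, and suppose that $L=\bigoplus_iG_i/G_{i+1}$ is a constrained algebra over $\mathbb F_p$. Then $L$ is periodic.
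\end{cor}

\begin{proof}
If $G_i^p\le G_{pi}$ for all $i$, then $p$th powers in $G$ make $L$ a restricted Lie algebra~\cite{Laz}, and $L$ is periodic by Proposition~\ref{prop:restricted}. Otherwise there is $g\in G_i$ with $g^p\in G_{i+e}\setminus G_{i+e+1}$ and $i+e<pi$. Choose $i$ and $g$ so that $e$ is minimal, and note that $e\ge1$. Then $G_j^p\le G_{j+e}$ for all $j\ge i$.

By the Hall--Petrescu formula, $(hk)^p\equiv h^pk^p$ modulo $H_2^pH_p$, where $H=\langle h,k\rangle$ and $H_n$ denotes its lower central series. Let $j\ge i$. Taking $h,k\in G_j$ we see that $h\mapsto h^p$ induces a linear map $L_j\to L_{j+e}$. Taking $h\in G_j$ and $k=[h,x]$ with $x\in G$, we find $[h^p,x]\equiv[h,x]^p$ modulo $G_{j+e+2}$. Thus we have a nonzero homomorphism of modules $L^i\to L$ of degree $e$.
\end{proof}

\section{A criterion for periodicity}\label{sec:criterion}

In this section we prove the following result.

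\begin{theorem}\label{thm:criterion}
If $L$ is insoluble and admits no cut, then $L$ is periodic.
\end{theorem}

We assume those hypotheses until the end of the section. As in Kac's theory of local Lie algebras~\cite{Kac}, the idea is that operators of negative degree determine a component of a module from the previous ones. The algebra $L$ has no such operators, and so we first produce some by recurrence.

\begin{lemma}\label{lemma:beta}
There are $W,V\in\X$ and a nonzero intertwiner $\beta\colon W\otimes V\to W$.
\end{lemma}

\begin{proof}
The limits of the shifts $L[k]$, with their bases, form a nonempty compact space which is invariant under shifts. By Birkhoff's recurrence theorem (see~\cite[Chapter~1]{Fur}) it contains a module $W$ such that $W[k_n]\to W$ for some sequence $k_n\to\infty$. We may assume that $L[k_n]$ converges to some $V$, and that the intertwiners $W\otimes L[k_n]\to W[k_n]$ given by the action converge to some $\beta$. By Lemma~\ref{lemma:triangle}(b), for large $n$ their supports all meet a fixed triangle of size $\ell$. Hence $\beta\ne0$.
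\end{proof}

Fix $V$, and consider two intertwiners $\beta'\colon W'\otimes V\to W'$ and $\beta''\colon W''\otimes V\to W''$, with $W',W''\in\X$. A {\em match} on an interval $J$ of integers is a family of linear bijections $W'_j\to W''_j$, for $j\in J$, with two properties. It commutes with the action of $L_1$ between consecutive degrees in $J$, and it carries $\beta'(\,\cdot\,,v)$ to $\beta''(\,\cdot\,,v)$ for every $v\in V_0$.

\begin{prop}\label{prop:match}
If $\beta'$ and $\beta''$ are nonzero, then every match on $(-\infty,0]$ extends to a match on $\Z$.
\end{prop}

\begin{proof}
Use the match to identify $W'_j=W''_j$ for $j\le0$. This identifies $W'/W'_{\ge1}$ and $W''/W''_{\ge1}$ with one module $N$. For $w\in W'_j$ with $j\le0$, and $v\in V$, let $D(w,v)$ be the image of $\beta'(w,v)-\beta''(w,v)$ in $N$. For $j<0$ and $x\in L_1$ we have
\begin{equation}\label{eq:D}
D(w,v)x=D(wx,v)+D(w,vx).
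\end{equation}

We first show that $D=0$. It vanishes for $v\in V_0$ by hypothesis. It vanishes for $j=0$ and $v\in V_{\ge1}$, because $N_{\ge1}=0$. Induction using Equation~\eqref{eq:D} shows that it vanishes for all $v\in V_{\ge0}$. Suppose $D\ne0$, and let $i$ be the largest integer such that $D$ is nonzero on $V_i$. For $v\in V_i$ Equation~\eqref{eq:D} reads $D(w,v)x=D(wx,v)$. Hence if $D(W'_{j+1},V_i)\ne0$ then $D(W'_j,V_i)\ne0$, and so $D(W'_j,V_i)\ne0$ for all sufficiently negative $j$. Let $\widetilde W$ be a limit of $W'[j]$ as $j\to-\infty$. In the limit $D$ becomes an intertwiner $\widetilde W\otimes V\to\widetilde W$ which is nonzero on $V_i$ and zero on $V_{\ge i+1}$. This is a cut, and we conclude that $D=0$.

Now consider the homomorphism
\[
\Theta'\colon W'\to\Hom(V,N),\qquad w\mapsto\beta'(w,\,\cdot\,)\bmod W'_{\ge1}.
\]
If its kernel were nonzero it would contain a tail $W'_{\ge a}$. The form associated with $\beta'$ would then vanish on $\Delta(a,b,0)$ for all $b\le-a$, against Lemma~\ref{lemma:triangle}(a). Hence $\Theta'$ is injective, and so is the analogous map $\Theta''$. The two maps agree in degrees at most $0$, because $D=0$, and those degrees generate $W'$ and $W''$. Therefore they have the same image, and they yield an isomorphism $W'\cong W''$ which extends the match.

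Under this isomorphism $\beta'-\beta''$ is an intertwiner with values in $W'_{\ge1}$. The associated form vanishes on a tail of $(W')^*$. Since there is no cut, $\beta'=\beta''$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Take $\beta\colon W\otimes V\to W$ from Lemma~\ref{lemma:beta}. It gives an intertwiner $W[k]\otimes V\to W[k]$ for each $k$. Because $F$ is finite, for every $n$ there are $\pi>0$ and a match between $W$ and $W[\pi]$ on some interval $[a,a+n]$. If one such match extends to $[a,\infty)$, then $L$ is periodic by Proposition~\ref{prop:module}.

Otherwise we have matches on arbitrarily long intervals $[a,b]$ which do not extend to $[a,b+1]$. Shift so that $b=0$, and pass to a limit. We obtain intertwiners $\beta'$ and $\beta''$, which are nonzero by Lemma~\ref{lemma:triangle}(a), and a match on $(-\infty,0]$. Whether a match extends to degree $1$ depends only on the data in degrees $0$ and $1$. Hence the limit match does not extend, which contradicts Proposition~\ref{prop:match}.
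\end{proof}

\section{Recovering the algebra of maximal class}\label{sec:recover}

This section completes the proof of Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:recover}
If $L$ is not periodic and admits a cut, then $L$ satisfies Assertion~(2) of Theorem~\ref{thm:main}.
\end{theorem}

Assume those hypotheses, so that $L$ is insoluble. For $A\in\X$ let $E(A)$ be the set of elements of $\End(A)$ which commute with $L$. Let $\Gamma(A)$ be the set of all $\gamma\in\End(A)$ such that $\gamma\cdot U_k=0$ for some $k$. By the Leibniz rule, $\Gamma(A)$ is a graded subalgebra and a submodule of $\End(A)$.

\begin{lemma}\label{lemma:Gamma}
Let $A\in\X$, and write $E=E(A)$ and $\Gamma=\Gamma(A)$.
\begin{itemize}
\item[(a)] The ring $E$ is a finite field. We have $\Gamma_0=E$, and $\Gamma_k=0$ for $k>0$.
\item[(b)] If $0\ne\gamma\in\Gamma_{-k}$ then $\gamma\cdot U_k\ne0$. In particular $\Gamma_{-k}$ has finite dimension.
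\item[(c)] The ring $\Gamma$ is commutative, and $\gamma^p=0$ for $\gamma\in\Gamma_{-k}$ with $k>0$.
\end{itemize}
Furthermore, $\Gamma(A)$ has infinite dimension for some $A\in\X$.
\end{lemma}

\begin{proof}
A nonzero homogeneous element of $E$ is invertible by Lemma~\ref{lemma:basic}, and so it has degree zero by Proposition~\ref{prop:module}. Thus $E$ is a division ring which embeds in $\End(A_0)$, and hence a finite field. If $\gamma\in\Gamma$ is homogeneous and nonzero, then the last nonzero space $\gamma\cdot U_k$ lies in $E$, and so $\gamma$ has degree $-k$. This proves~(a) and~(b).

Let $\gamma\in\Gamma_{-k}$ and $\gamma'\in\Gamma_{-k'}$. Apply $k+k'$ elements of $L_1$ to $\gamma\gamma'$, and expand by the Leibniz rule. Only the terms in which $k$ of them act on $\gamma$ survive, and those are products of two elements of $E$. The result is the same for $\gamma'\gamma$, whence $\gamma\gamma'=\gamma'\gamma$ by~(b). It follows that $\gamma^p\cdot x=p\gamma^{p-1}(\gamma\cdot x)=0$ for $x\in L$. Thus $\gamma^p\in E$, and $\gamma^p=0$ if $k>0$.

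Finally, let $t$ be a cut on $(A,B,C)$ which is nonzero on $C_k$ and zero on $C_{\ge k+1}$. It defines a homomorphism $\theta\colon C\to\Hom(A,B^*)$. The space $\theta(C_k)$ consists of module homomorphisms, and so it contains an isomorphism $h$. Then $\theta(C)h^{-1}\subseteq\Gamma(A)$. For every $j\le k$ we have $\theta(C_j)\ne0$, because $C_jU_{k-j}=C_k$.
\end{proof}

Among the modules $A\in\X$ for which $\Gamma(A)$ has infinite dimension, fix one with $|E(A)|$ as large as possible. This can be done because $\dim A_0\le\dim U_r$. We write $E=E(A)$ and $\Gamma=\Gamma(A)$, we let $\rho\colon L\to\End_E(A)$ be the representation, and we let $\ell_0$ be the constant of Lemma~\ref{lemma:rigid}.

Let $O$ be the subalgebra of $\Gamma$ generated by a tail $\Gamma_{\ge-k}$. By Lemma~\ref{lemma:Gamma} it is an $L$-invariant commutative $E$-algebra of finite dimension, and its part $\m$ of negative degree is a nilpotent ideal with $O/\m=E$. Let $\g$ be the restricted Lie subalgebra of $\End_E(A)$, over $E$, generated by $\rho(L)$. It is positively graded, it satisfies $[\g,\g]\subseteq E\rho(L)$, and it acts on $O$ by derivations. The stabilizer $\s$ of $\m$ in $\g$ is a graded restricted subalgebra, and it acts on $\bar A=A/A\m$.

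According to Lemma~\ref{lemma:coinduced} we may identify
\[
O=E[\xi_1,\dots,\xi_m]/(\xi_1^p,\dots,\xi_m^p),\qquad A=\bar A\otimes_EO,
\]
where $\xi_i$ has degree $-d_i<0$. The lowest degree in $O$ is $-\delta$, where $\delta=(p-1)\sum_id_i$, and we choose $0\ne\omega\in O_{-\delta}$. The same lemma says that each $x\in L_1$ acts as
\begin{equation}\label{eq:x}
\rho(x)=1\otimes x_O+\sum_\alpha X_\alpha\otimes\xi^\alpha .
\end{equation}
Here $x_O$ is the derivation $\gamma\mapsto\gamma\cdot x$ of $O$. Each $X_\alpha$ is induced on $\bar A$ by an element of the restricted enveloping algebra $u(\s)$ which is homogeneous of degree between $1$ and $\delta+1$.

Since $\Gamma$ has infinite dimension, we may choose $k$ so large that $m\ge\ell_0+4r+3$. Setting $d=\max_id_i$ we have $\delta\ge d+m-1$, and therefore
\begin{equation}\label{eq:delta}
\delta\ge d+\ell_0+4r+2 .
\end{equation}
From now on we use the word {\em weight} for the gradings inherited from $A$ and $L$.

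\begin{lemma}\label{lemma:gaps}
The space $\bar A$ has a homogeneous $E$-basis $(v_k)_{k\in\Z}$, whose weights $b_k$ satisfy
\[
\delta-r<b_{k+1}-b_k\le\delta+1 .
\]
If $0\ne\gamma\in O_i$ then $\gamma\cdot U_j=O_{i+j}$ for all $j\ge r$. There are $E$-linear bijections $O_i\to A_{b_0+i}$, for $-\delta+r\le i\le-r$, which commute with the action of $L_1$ in that range.
\end{lemma}

\begin{proof}
Let $0\ne v\in\bar A_b$, and put $N'=\bar A_{\ge b+1}$ and $N=Ev+N'$. By Equation~\eqref{eq:x} both $N\otimes O$ and $N'\otimes O$ are $L$-submodules of $A$. The former contains $v\otimes\omega$, of weight $b-\delta$, and hence contains $A_{\ge b-\delta+r}$. Consequently $N\supseteq\bar A_{\ge b-\delta+r}$. This shows that $\bar A_b=Ev$, and that the previous weight of $\bar A$ is less than $b-\delta+r$. Because $A_{b+1}\ne0$, the next weight of $\bar A$ is at most $b+1+\delta$. Since $A$ is nonzero in all weights, the first assertion follows.

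By Equation~\eqref{eq:x} the quotient $(N\otimes O)/(N'\otimes O)$ is isomorphic to a shift of the $L$-module $O$. This gives the second assertion, because $A$ is constrained. The third follows because $N\otimes O$ contains $A_{\ge b-\delta+r}$, while $N'\otimes O$ is zero in weights up to $b-r$.
\end{proof}

Let $M_1$ be the space of operators induced on $\bar A$ by the components of $\s$ of weight at most $\delta+1$. Note that $2(\delta-r)>\delta+1$. By Lemma~\ref{lemma:gaps}, each element of $M_1$ maps every $v_k$ into $Ev_{k+1}$. Any nonzero operator induced by a homogeneous element of $\s$ has weight greater than $\delta-r$, and so a product of two of them has weight greater than $\delta+1$. Hence the operators $X_\alpha$ in Equation~\eqref{eq:x} belong to $M_1$.

Let $M$ be the Lie algebra over $E$ generated by $M_1$. It is graded as $M=\bigoplus_{k\ge1}M_k$, where $M_k$ moves each basis vector $k$ steps forward. Each $M_k$ is graded by weight, and
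\begin{equation}\label{eq:weights}
\text{the weights of $M_k$ lie in the interval $\bigl(k(\delta-r),\,k(\delta+1)\bigr]$.}
\end{equation}
Equation~\eqref{eq:x} gives $\rho(L)\subseteq\mathcal G(M,O)$. Since $L^{\delta+1}$ acts trivially on $O$, we have $\rho(L^{\delta+1})\subseteq M\otimes O$. Comparing weights we find
\begin{equation}\label{eq:layers}
\begin{gathered}
\rho(L^{\delta+2})\subseteq M^2\otimes O,\qquad
\rho(L^{3\delta-3r})\subseteq M^3\otimes O,\\
\rho(L_j)\subseteq M_2\otimes O\quad\text{for }\delta+2\le j\le2\delta-3r .
\end{gathered}
\end{equation}
An element of $M\otimes O$ induces on $\bar A$ its {\em constant term}, that is, its image modulo $M\otimes\m$. The elements of $M^2$ are induced by elements of $[\s,\s]\subseteq E\rho(L)$. Therefore
\begin{equation}\label{eq:constant}
\begin{gathered}
\text{every element of $M^2$ of weight $j$ is the constant term}\\
\text{of some element of $E\rho(L_j)$.}
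\end{gathered}
\end{equation}

\begin{lemma}\label{lemma:M2}
We have $M_2=EY$ for a nonzero element $Y$, of weight $e$ say, and $\rho(L_j)=Y\otimes O_{j-e}$ for all $j$ in the interval $J=[\delta+2+r,\,2\delta-3r]$.
\end{lemma}

\begin{proof}
We have $M_2\ne0$ by Equation~\eqref{eq:layers}. Let $Y_1,\dots,Y_s$ be an $E$-basis of $M_2$, with $Y_a$ of weight $e_a$, so that $2\delta-2r<e_a\le2\delta+2$. For $u\in L^{\delta+2}$ let $\phi_a(u)\in O$ be the coefficient of $Y_a$ in $\rho(u)$. Modulo $M^3\otimes O$, only the first term in Equation~\eqref{eq:x} acts on $M^2\otimes O$. Hence $\phi_a\colon L^{\delta+2}\to O$ is a homomorphism of $L$-modules, of degree $-e_a$.

By~\eqref{eq:constant} the map $\phi_a$ is nonzero on $L_{e_a}$. As $L$ is $r$-constrained, $\phi_a$ is injective on $L_j$ for $\delta+2\le j\le e_a-r$. In particular it is nonzero on $L_{\delta+2}$, and so by Lemma~\ref{lemma:gaps} it maps $L_j$ onto $O_{j-e_a}$ for $j\ge\delta+2+r$. Thus $\phi_a\colon L_j\to O_{j-e_a}$ is bijective for $j\in J$.

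Suppose $s\ge2$. For $j\in J$ the weights $j-e_1$ and $j-e_2$ lie between $-\delta+r$ and $-r$, where Lemma~\ref{lemma:gaps} identifies $O$ with a part of $A$. The inverse of $\phi_1$, followed by $\phi_2$, is then a family of maps between components of $A$ which commutes with $L_1$. It is defined on an interval of length $\delta-4r-2\ge\ell_0$, and its degree $e_1-e_2$ has absolute value at most $2r+1$. By Lemma~\ref{lemma:rigid} there is $\lambda\in E$ such that $\phi_2=\lambda\phi_1$ on $L_j$ for $j\in J$, and hence for all larger $j$ as well. Consequently, in every element of $E\rho(L_{e_2})$ the coefficient of $Y_2$ is $\lambda$ times that of $Y_1$. But by~\eqref{eq:constant} one of those elements has constant term $Y_2$, a contradiction.

Thus $s=1$. The last assertion follows from Equation~\eqref{eq:layers} and the bijectivity of $\phi_1$.
\end{proof}

\begin{lemma}\label{lemma:M3}
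We have $\rho(L^{3\delta-3r})\subseteq M^3\otimes O\subseteq\rho(L)$.
\end{lemma}

\begin{proof}
The identity
\[
[\rho(u)\gamma,\rho(x)]=\rho([u,x])\gamma+\rho(u)(\gamma\cdot x),
\]
for $u,x\in L$ and $\gamma\in O$, shows that
\[
I=\{u\in L:\rho(u)O_{\ge-d}\subseteq\rho(L)\}
\]
is an ideal of $L$. By Equation~\eqref{eq:delta} both $2\delta-3r$ and $2\delta-3r-d$ belong to $J$. Hence Lemma~\ref{lemma:M2} gives $L_{2\delta-3r}\subseteq I$, and so $L^{2\delta-3r}\subseteq I$.

Let $u\in L_j$ with $j\ge3\delta-3r$. Multiply $\rho(u)$ by a nonzero monomial of $O$, one factor at a time, each factor being a scalar or some $\xi_i$. The weight never drops below $2\delta-3r$, and so each partial product lies in $\rho(I)$. Therefore the $O$-module $R=\rho(L^{3\delta-3r})O$ is contained in $\rho(L)$.

We have $R\subseteq M^3\otimes O$ by Equation~\eqref{eq:layers}, and $R+M^3\otimes\m=M^3\otimes O$ by~\eqref{eq:weights} and~\eqref{eq:constant}. Since $\m$ is nilpotent, $R=M^3\otimes O$.
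\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:recover}]
In view of Lemma~\ref{lemma:M3} and~\eqref{eq:weights}, it remains to show that $M$ has maximal class. It has infinite dimension by Lemma~\ref{lemma:M3}, and so all $M_k$ are nonzero.

Let $k\ge3$, and let $Z\in M_k$ be a nonzero homogeneous element of least weight $b$. Then $(EZ+M^{k+1})\otimes O$ is an ideal of $\rho(L)$. It contains $Z\otimes\omega$, of weight $b-\delta$, and so it contains $\rho(L^{b-\delta+r})$. The latter contains $M_k\otimes1$. Hence $M_k=EZ$. Together with Lemma~\ref{lemma:M2} this gives $\dim_EM_k=1$ for all $k\ge2$.

Let $C\subseteq M_1$ be the centralizer of $M_2$, which has codimension one, and choose $X\in M_1\setminus C$. For $X',X''\in C$ the Jacobi identity gives $[[X',X''],X]=0$, whence $[X',X'']=0$. If $\dim_EM_1>2$, then some nonzero element of $C$ commutes with $X$ as well, because $\dim_EM_2=1$. Thus $M$ has a nonzero central element $Z$, which we may take homogeneous of positive weight. Then $Z\otimes1$ commutes with $\rho(L)$, against Lemma~\ref{lemma:Gamma}(a). Therefore $\dim_EM_1=2$.
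\end{proof}

The same construction shows that the second alternative of Theorem~\ref{thm:main} is not needed for restricted algebras.

\begin{prop}\label{prop:restricted}
If $(\ad u)^p$ is an inner derivation for every homogeneous $u\in L$, then $L$ is periodic.
\end{prop}

\begin{proof}
Suppose not. Then $L$ admits a cut, and we may use the notation of this section. If $(\ad u)^p=\ad u'$ with $u$ and $u'$ homogeneous, then $\rho(u)^p-\rho(u')$ has positive weight and commutes with $\rho(L)$, and so it vanishes. Hence $\g=E\rho(L)$.

Let $X\in M_1$ be induced by a homogeneous $D\in\s$. If $X\ne0$ then $D^p\in E\rho(L^{\delta+1})\subseteq M\otimes O$. Thus its constant term $X^p$ belongs to $M$, and hence to $M_p$. Let $K$ be an infinite extension of $E$. By Jacobson's formula, $Z^p\in M_p\otimes K$ for all $Z\in M_1\otimes K$. As $M$ has only finitely many distinct two-step centralizers, we may choose $Z$ so that $\ad Z$ is injective on $M^2\otimes K$. Then $[Z^p,Z]=0$ forces $Z^p=0$, and so $(\ad Z)^p=0$, which is a contradiction.
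\end{proof}

\section{General calculations in a constrained module}\label{sec:general}

Here we prove the three auxiliary results used above. The first is in the spirit of the upper bound on constituent lengths in algebras of maximal class~\cite{CMN}. Suppose $L$ is insoluble, and for each $n$ choose $n'$ such that $L^{n'}\subseteq[L^n,L^n]$.

\begin{lemma}\label{lemma:run}
Let $W$ be a constrained module, or else let $W=L$ and $a\ge1$. Suppose $W_iL_j=0$ whenever $i\ge a$, $j\ge n$ and $i+j<a+n'$. Then $W_{\ge a}L^n=0$. If $W$ is a constrained module then $WL^n=0$.
\end{lemma}

\begin{proof}
Assume inductively that $W_iL_j=0$ for $i\ge a$, $j\ge n$ and $i+j<h$, where $h\ge a+n'$. The space $L_{n'}$ is spanned by products $[u,v]$ of homogeneous elements of $L^n$. For $w\in W_{h-n'}$ we have $wu=wv=0$, and so $w[u,v]=0$. Hence $W_{h-n'}L_{n'}=0$. By the support argument, $W_iL_j=0$ for all $i\ge a$ and $j\ge n$ with $i+j=h$. This proves that $W_{\ge a}L^n=0$.

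If $W$ is constrained, it follows that $(W^*)_iL_j=0$ whenever $j\ge n$ and $i+j\le-a$. Thus $W^*$ satisfies the hypothesis for all sufficiently negative values of $a$. Hence $L^n$ annihilates $W^*$, and therefore $W$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:X}]
Consider the following property of a module $W$: for all $a$ and $n$ there are $i\ge a$ and $j\ge n$, with $i+j<a+n'$, such that $W_iL_j\ne0$. By Lemma~\ref{lemma:run} every module in $\X$ has this property, and so does $L$ for $a\ge1$. The property passes to limits. It implies that no $L^n$ annihilates a tail of $W$, and hence that all tails are faithful. Closure under shifts and duals follows from Lemma~\ref{lemma:basic}.
\end{proof}

In the remaining two lemmas $A$, $E$ and $\Gamma$ are as chosen after Lemma~\ref{lemma:Gamma}.

\begin{lemma}\label{lemma:rigid}
There is an integer $\ell_0\ge0$ with the following property. Let $b-a\ge\ell_0$ and $|e|\le2r+1$, and let $\psi\colon A_j\to A_{j+e}$, for $a\le j\le b$, be $F$-linear maps which commute with the action of $L_1$ in that range. Then $\psi$ is multiplication by an element of $E$.
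\end{lemma}

\begin{proof}
Let $a\le c\le b$. If $\psi$ agrees with $\lambda\in E$ on $A_c$, then it agrees with $\lambda$ on the whole range. This holds above $c$ because $A_jL_1=A_{j+1}$, and below $c$ because no $U_k$ annihilates a nonzero element of $A$. Here $\lambda=0$ if $e\ne0$.

Suppose there are counterexamples of unbounded length. We may assume they have the same $e$. Shift each so that a middle point of $[a,b]$ becomes $0$, and pass to a limit, along with all homogeneous elements of $\Gamma$. We obtain $A'\in\X$, a homomorphism of unital algebras $\Gamma\to\Gamma(A')$ which commutes with $L$, and an element of $E(A')$ which lies outside the image of $E$. That homomorphism is injective on the field $E$, and hence on $\Gamma$ by Lemma~\ref{lemma:Gamma}(b). Thus $\Gamma(A')$ has infinite dimension and $|E(A')|>|E|$, against the choice of $A$.
\end{proof}

Our last lemma is a graded case of the imprimitivity argument of Blattner~\cite{Bla}, which also underlies Block's theorem on differentiably simple rings~\cite{Blo}. We prove it in the form we need, with $O$, $\m$, $\g$, $\s$ and $\bar A$ as in Section~\ref{sec:recover}.

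\begin{lemma}\label{lemma:coinduced}
There is a graded isomorphism of $O$ with a truncated polynomial ring $E[\xi_1,\dots,\xi_m]/(\xi_1^p,\dots,\xi_m^p)$, where $\xi_i$ has degree $-d_i<0$. There is also a graded isomorphism of $O$-modules $A\cong\bar A\otimes_EO$, inducing the identity on $\bar A$, under which each $x\in L_1$ acts as in Equation~\eqref{eq:x}.
\end{lemma}

\begin{proof}
The pairing $\m\times\g\to E$ given by $(\gamma,D)\mapsto\gamma\cdot D\bmod\m$ has right kernel $\s$. Choose a homogeneous basis $D_1,\dots,D_m$ of a complement to $\s$ in $\g$, of degrees $d_1,\dots,d_m$, and homogeneous elements $\gamma_1,\dots,\gamma_m\in\m$ dual to it. For $\alpha\in\{0,\dots,p-1\}^m$ write $D^\alpha=D_1^{\alpha_1}\cdots D_m^{\alpha_m}$. By the Poincar\'e--Birkhoff--Witt theorem, $u(\g)=\bigoplus_\alpha D^\alpha u(\s)$.

Let $P$ be the truncated polynomial ring in the statement. Let $V$ be either $O$ or $A$, and use a bar for reduction modulo $V\m$. Define a graded map
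\[
\Phi_V\colon V\to\bar V\otimes_EP,\qquad
\Phi_V(v)=\sum_\alpha\overline{vD^\alpha}\otimes\frac{\xi^\alpha}{\alpha!}.
\]
The Leibniz rule gives $\Phi_V(v\gamma)=\Phi_V(v)\Phi_O(\gamma)$ for $\gamma\in O$. In particular $\Phi_O\colon O\to P$ is a homomorphism of algebras. It is surjective, because $\Phi_O(\gamma_i)\equiv\xi_i$ modulo terms of order at least two. Hence the image of $\Phi_A$ is a $P$-submodule which maps onto $\bar A$. As the maximal ideal of $P$ is nilpotent, $\Phi_A$ is surjective too.

The kernel of $\Phi_V$ is the largest $\g$-submodule of $V$ contained in $V\m$. For $V=O$ it is zero by Lemma~\ref{lemma:Gamma}(b). For $V=A$, a nonzero kernel would give $A_{\ge a}\subseteq A\m$ for some $a$. Since $\m$ has negative degrees this implies $A_{\ge a}\subseteq A_{\ge a}\m$, which is impossible because $\m$ is nilpotent. Thus both maps are isomorphisms, and we use them as identifications.

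Finally, let $x\in L_1$, and write $\rho(x)D^\alpha=\sum_\beta D^\beta h_{\alpha\beta}$ in $u(\g)$, with $h_{\alpha\beta}\in u(\s)$ homogeneous. The degree of $h_{\alpha0}$ is $1+\sum_i\alpha_id_i$, which lies between $1$ and $\delta+1$. If $v=\bar v\otimes1$ then $\overline{vD^\beta}=0$ for $\beta\ne0$, and so
\[
vx=\sum_\alpha\bar vh_{\alpha0}\otimes\frac{\xi^\alpha}{\alpha!}.
\]
Together with $(v\gamma)x=(vx)\gamma+v(\gamma\cdot x)$ this gives Equation~\eqref{eq:x}, where $X_\alpha$ is induced by $h_{\alpha0}/\alpha!$.
\end{proof}

\end{document}
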